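\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\prob}{{\bf P}}
\newcommand{\E}{{\bf E}\,}
\newcommand{\one}{{\bf 1}}
\newcommand{\C}{{\cal C}}
\newcommand{\G}{{\cal G}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kl}{{\rm kl}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Critical percolation on transitive graphs:\\ a logarithmic bound in all dimensions above two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We bound the cluster sizes in critical bond percolation on $\Z^D$ for every $D\ge3$, and on every unimodular transitive graph of faster than quadratic growth. The cluster of a vertex has at least $k$ vertices with probability at most $C(\log k)^{-\gamma}$, where $\gamma>0$ is an absolute constant.

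The same bound holds for finite clusters uniformly in $p$, and it has a counterpart on finite transitive graphs of bounded degree with $n$ vertices and diameter at most $n^{1/2-\eps}$. There the second largest cluster has expected size at most $n/(\log n)^{c}$ at every $p$, including the critical window. The proof rests on a new correlation inequality, proved by an entropy argument. It also gives a short independent proof that there is no infinite cluster at criticality in $\Z^3$.
\end{abstract}

\section{Introduction}

Let $G$ be a connected vertex-transitive graph of degree $d$ with $n\le\infty$ vertices, let $o$ be one of its vertices, and let $p\in[0,1]$. In $p$-bond percolation each edge is open with probability $p$, independently of the others. We write $\C(x)$ for the open cluster of $x$. If $n=\infty$, then $p_c$ is the supremum of the $p$ for which all clusters are almost surely finite. If $n<\infty$, then $\C_1,\C_2,\ldots$ are the clusters in decreasing order of size, with ties broken at random.

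On the complete graph \cite{ER} the largest critical clusters have size of order $n^{2/3}$, and the density of the giant cluster rises continuously from zero. Nachmias and Peres \cite{NP} proved the same mean-field picture for random regular graphs. They asked for criteria under which a specific graph displays it; one such criterion is the triangle condition \cite{BCHSS}. Mean-field exponents are not expected in low dimensions, for instance on the three-dimensional torus. For a general transitive graph the basic questions are therefore whether the transition is continuous, and how fast the critical cluster size distribution decays.

Polynomial decay of $\prob_{p_c}(|\C(o)|\ge k)$ is known on $\Z^2$ \cite{Ke}, on $\Z^D$ for $D\ge11$ \cite{HS,BA,FH}, and on transitive graphs of exponential growth \cite{H1,H2}. For $\Z^3$ it was long open whether this probability tends to zero at all. Kozma and Nitzan \cite{KN} reduced that question to a conjectured gluing inequality. It was settled in 2026: see \cite{O1} for $\Z^3$ and \cite{O2} for all quasi-transitive graphs with $p_c<1$. These theorems assert no rate. In this paper we prove a logarithmic rate, uniformly over $p$ and over a large class of finite and infinite graphs. We know of no earlier bound of this strength on $\Z^3$. Our proof uses neither the gluing inequality nor the results of \cite{O1,O2}.

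\medskip
The main new ingredient holds on every finite graph. Fix a set $\Gamma$ of vertices, called {\em roots}. A cluster is {\em rooted} if it contains a root, and $N(A)$ is the number of rooted clusters that meet the vertex set $A$.

\begin{prop}\label{three} {\bf [Three-cluster inequality]}
Let the edges of a finite multigraph be open independently, with probabilities $p_e\in(0,1)$. Given vertex sets $L,R,Y$, let ${\cal B}$ be the event that $N(L)\ge1$, $N(R)\ge1$, $N(Y)=0$, and no rooted cluster meets both $L$ and $R$. Then
$$ \prob({\cal B})\le \prob\big(N(Y)=0\big)^{1/8}\ \E\big(N(L\cup R)-1\big)_+ . $$
\end{prop}

When $L=\{x\}$ and $R=\{z\}$ this reads
\begin{equation}\label{special}
\prob\big(Y\not\lr\Gamma \ \big|\ x\lr\Gamma,\ z\lr\Gamma,\ x\not\lr z\big)\le\prob(Y\not\lr\Gamma)^{1/8}.
\end{equation}
The conditioning is not monotone and may have arbitrarily small probability. Even so, it cannot destroy a likely connection. The closest results we know are the three-point inequalities of Gladkov and Zimin \cite{GZ} and Gladkov \cite{Gl}, which show that bond percolation cannot imitate a single hyperedge.

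Write $B(r)$ for the ball of radius $r$ about $o$. An infinite graph grows {\em faster than quadratically} if $\limsup_r|B(r)|/r^2=\infty$. Recall that Cayley graphs and amenable transitive graphs are unimodular \cite[Chapter 8]{LP}.

\begin{thm}\label{crit} {\bf [At criticality]}
There is an absolute constant $\gamma>0$ with the following property. If $G$ is an infinite unimodular transitive graph of degree $d$ that grows faster than quadratically, for instance $\Z^D$ with $D\ge3$, then
$$ \prob_{p_c}\big(|\C(o)|\ge k\big)\le C(d)\,(\log k)^{-\gamma}\qquad\hbox{for all }k\ge2 . $$
\end{thm}

This is a special case of a bound that holds for all $p$. For $\alpha\in(0,1]$ let $\G(d,\alpha)$ consist of the infinite graphs in Theorem \ref{crit}, together with the finite connected transitive graphs of degree $d$ and diameter at most $n^{1/(2+\alpha)}$. Call a cluster {\em giant} if it is infinite, or if $n<\infty$ and it is $\C_1$. For real $k\ge1$ put
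$$ \pi_p(k)=\prob_p\big(|\C(o)|\ge k\big),\qquad T_p(k)=\prob_p\big(|\C(o)|\ge k,\ \C(o)\hbox{ is not giant}\big), $$
and let $\theta_G(p)$ be the probability that $\C(o)$ is giant. In the next three statements $\gamma>0$ depends only on $\alpha$, and $C$ depends only on $d$ and $\alpha$.

\begin{thm}\label{uniform} {\bf [Uniform tail bound]}
For all $G\in\G(d,\alpha)$, $p\in[0,1]$ and $k\ge2$,
$$ T_p(k)\le C(\log k)^{-\gamma}. $$
Moreover, if $\pi_p(k)\ge C(\log k)^{-\gamma}$ for some $k\ge2$, then $T_p(m)\le4m^{-\alpha/100}$ for all $m\ge k$.
\end{thm}

For a fixed infinite graph and a fixed $p>p_c$, much stronger bounds on $T_p$ were proved in \cite{DERST}. The point of Theorem \ref{uniform} is that its constants do not deteriorate as $p$ approaches $p_c$.

We turn to finite graphs. Alon, Benjamini and Stacey \cite{ABS} conjectured that $|\C_2|=o(n)$ at every $p$ on transitive graphs of bounded degree and diameter $o(n/\log n)$. Easo and Hutchcroft \cite{EH1} proved this for supercritical $p$, with a bound that depends on the distance to criticality; see also \cite{Ea}. Under our stronger condition on the diameter we obtain a rate that holds throughout the critical window.

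\begin{thm}\label{finite} {\bf [Finite graphs]}
For every finite $G\in\G(d,\alpha)$ and every $p\in[0,1]$,
$$ \E|\C_2|+\E\Big|\,|\C_1|-\theta_G(p)\,n\Big|\le Cn(\log n)^{-\gamma}. $$
If in addition $\theta_G(p)\ge C(\log n)^{-\gamma}$, then $\E|\C_2|\le5n^{1-\alpha/200}$.
\end{thm}

Finally, the density of the giant cluster has a universal modulus of continuity, jointly in the parameter and in the graph. The corresponding locality of $p_c$ is a theorem of Easo and Hutchcroft \cite{EH2}.

\begin{cor}\label{modulus}
Let $R\ge4$. Suppose that $G,G'\in\G(d,\alpha)$ have at least $R$ vertices and isomorphic rooted balls of radius $R$, and that $|p-p'|\le1/R$. Then
$$ |\theta_G(p)-\theta_{G'}(p')|\le C(\log R)^{-\gamma}. $$
\end{cor}

In particular, for $D\ge3$ we have $\theta_{\Z^D}(p_c+s)\le C(\log(1/s))^{-\gamma}$ for small $s>0$. Also, on the $D$-dimensional torus with $n$ vertices, $\E|\C_1|\le Cn(\log n)^{-\gamma}$ at $p_c(\Z^D)$.

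\medskip
The idea of the proof is as follows. By an argument of Aizenman, Kesten and Newman \cite{AKN}, two neighbors lie in distinct clusters of size at least $k$ with probability $O(k^{-1/2})$. Cerf \cite{Ce} extended such two-arm bounds to points at distance $r$, at the cost of a power of $r$ that grows with the dimension. We show that the cost is only about $r$ when $\pi_p$ decays very slowly up to $k$. Indeed, suppose that a path meets two large clusters. By Proposition \ref{three} its middle part is then likely to meet a large cluster as well, so one half of the path already meets two of them. Halving repeatedly, we find that large clusters within distance almost $k^{1/2}$ of each other coincide. In dimension above two they must then have far more than $k$ vertices, and the argument can be repeated at a larger scale.

Proposition \ref{three} is proved in Section 2. Section 3 introduces the ghost field and the halving step, and Section 4 contains the estimates that feed into it. In Section 5 we prove the two-arm bound at large distances. Theorem \ref{uniform} is proved in Section 6, and the remaining results are deduced in Section 7. Section 8 lists some open problems. Logarithms are natural unless a base is shown, and we omit the subscript $p$ when it is fixed.

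\section{Proof of the three-cluster inequality (Prop. \ref{three})}

For probability measures $\nu,\mu$ on a finite set let $H(\nu|\mu)=\sum\nu\log(\nu/\mu)$ be the relative entropy. If $\nu$ is supported on an event $U$, then $H(\nu|\mu)\ge\log(1/\mu(U))$, with equality when $\nu=\mu(\cdot\,|\,U)$. Write $\kl(a,b)$ for the relative entropy of a Bernoulli$(a)$ variable with respect to a Bernoulli$(b)$ variable. It is increasing in $b$ for $b\ge a$. Define
$$ \kappa_p(w)=\kl\big(p(1-w),p\big),\qquad w\in[0,1]. $$

\begin{lemma}\label{kappa}
For each $p\in(0,1)$ the function $\kappa_p$ is convex and increasing, $\kappa_p(0)=0$, and $\kappa_p(w/2)\ge\kappa_p(w)/8$.
\end{lemma}

\noindent{\bf Proof.} We have $\kappa_p(0)=\kappa_p'(0)=0$ and
$$ \kappa_p''(w)=\frac p{1-w}+\frac{p^2}{1-p+pw}. $$
Write $\kappa_p=g_1+g_2$ accordingly, where each $g_i$ vanishes at $0$ together with its derivative. The function $g_1(w)=p\sum_{j\ge2}w^j/(j(j-1))$ lies between $pw^2/2$ and $pw^2$, so $g_1(w/2)\ge g_1(w)/8$. Since $g_2''$ is decreasing and $g_2(w)=w^2\int_0^1(1-t)g_2''(tw)\,dt$, we have $g_2(w/2)\ge g_2(w)/4$. \qed

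We explore the clusters that meet $Y$. Fix an order on the edges and start with $W=Y$. At each step reveal the first unrevealed edge with exactly one endpoint in $W$. If it is open, add its other endpoint to $W$. Stop when no such edge is left. The final record determines whether $N(Y)=0$.

A {\em history} $\sigma$ is a possible record of the exploration at a time when it has not yet stopped. We identify $\sigma$ with the event that this record occurs. Let $e_\sigma$ be the next edge to be revealed, let $v_\sigma$ be its endpoint outside $W$, and abbreviate $\kappa_\sigma=\kappa_{p_{e_\sigma}}$. For measures $\nu\ll\mu$ on configurations put
$$ \Delta(\nu,\mu)=\sum_\sigma\nu(\sigma)\,\kl\big(\nu(e_\sigma\hbox{ open}\,|\,\sigma),\ \mu(e_\sigma\hbox{ open}\,|\,\sigma)\big). $$
By the chain rule, this is the relative entropy between the two laws of the final record. Hence $\Delta(\nu,\mu)\le H(\nu|\mu)$. Relative entropies of explorations were used in percolation in \cite{DM,H3}, to compare different values of $p$.

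Call a vertex rooted if its cluster is rooted. An event is {\em determined by the rooted clusters} if it depends only on the collection of their vertex sets.

\begin{lemma}\label{drift}
Let ${\cal A}\subset\{N(Y)=0\}$ be determined by the rooted clusters, and let $\sigma$ be a history with $\prob({\cal A}\cap\sigma)>0$. Then
$$ \prob(e_\sigma\hbox{ open}\,|\,{\cal A},\sigma)=p_{e_\sigma}\big(1-\prob(v_\sigma\hbox{ rooted}\,|\,{\cal A},\sigma)\big). $$
\end{lemma}

\noindent{\bf Proof.} On ${\cal A}\cap\sigma$ the endpoint of $e_\sigma$ in $W$ is connected to $Y$, so it is not rooted. If $v_\sigma$ is rooted, then $e_\sigma$ must therefore be closed. If $v_\sigma$ is not rooted, then changing the state of $e_\sigma$ does not affect the rooted clusters. Thus the event ${\cal A}\cap\sigma\cap\{v_\sigma\hbox{ not rooted}\}$ is invariant under this change. Given this event, $e_\sigma$ is open with probability $p_{e_\sigma}$. \qed

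\noindent{\bf Proof of Proposition \ref{three}.} We may assume that $\prob({\cal B})>0$. Put
$$ \nu=\prob(\cdot\,|\,{\cal B}),\qquad u=\prob(N(Y)=0),\qquad F=\E(N(L\cup R)-1)_+, $$
and let $w(\sigma)=\nu(v_\sigma\hbox{ rooted}\,|\,\sigma)$. Lemma \ref{drift} gives
\begin{equation}\label{total}
\sum_\sigma\nu(\sigma)\,\kappa_\sigma(w(\sigma))=\Delta(\nu,\prob)\ge\log(1/u).
\end{equation}

Fix an order on the vertices. On ${\cal B}$, let $K_1$ be the cluster of the first rooted vertex of $L$, and let $K_2$ be the cluster of the first rooted vertex of $R$. These two clusters are disjoint. For $i=1,2$ put
$$ w_i(\sigma)=\nu\big(v_\sigma\hbox{ rooted},\ v_\sigma\notin K_i\,\big|\,\sigma\big), $$
so that $w_1+w_2\ge w$. We claim that
\begin{equation}\label{half}
\sum_\sigma\nu(\sigma)\,\kappa_\sigma(w_i(\sigma))\le\log\frac F{\prob({\cal B})},\qquad i=1,2.
\end{equation}
By Lemma \ref{kappa},
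$$ \kappa_\sigma(w_1)+\kappa_\sigma(w_2)\ge2\kappa_\sigma(w/2)\ge\tfrac14\kappa_\sigma(w). $$
So (\ref{total}) and (\ref{half}) give $\frac14\log(1/u)\le2\log(F/\prob({\cal B}))$, which is the proposition.

By symmetry it suffices to prove (\ref{half}) for $i=1$. Let $K$ range over the vertex sets with $\nu(K_1=K)>0$. Each of them contains a root, meets $L$, and misses $R$ and $Y$. Let ${\cal R}_K$ be the event that $K$ is a cluster and that some rooted cluster meets $R$. Then
$$ {\cal B}\cap\{K_1=K\}\subset{\cal R}_K\qquad\hbox{and}\qquad\sum_K\one_{{\cal R}_K}\le(N(L\cup R)-1)_+ . $$
Put $\nu_K=\nu(\cdot\,|\,K_1=K)$ and $\mu_K=\prob(\cdot\,|\,{\cal R}_K)$. By concavity of the logarithm,
\begin{equation}\label{upper}
\sum_K\nu(K_1=K)\,H(\nu_K|\mu_K)=\sum_K\nu(K_1=K)\log\frac{\prob({\cal R}_K)}{\prob({\cal B})\,\nu(K_1=K)}\le\log\frac F{\prob({\cal B})}.
\end{equation}

Now take a history $\sigma$ with $\nu_K(\sigma)>0$ and $v_\sigma\notin K$. Then $e_\sigma$ has no endpoint in $K$. The event that $K$ is a cluster depends only on the edges touching $K$. Given this event, ${\cal R}_K$ says that $R$ is connected to a root outside $K$, which is increasing in the other edges. Hence
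$$ \mu_K(e_\sigma\hbox{ open}\,|\,\sigma)\ge p_{e_\sigma}. $$
On the other hand, Lemma \ref{drift} applies to ${\cal B}\cap\{K_1=K\}$ and gives
$$ \nu_K(e_\sigma\hbox{ open}\,|\,\sigma)=p_{e_\sigma}(1-w_K(\sigma)),\qquad w_K(\sigma)=\nu_K(v_\sigma\hbox{ rooted}\,|\,\sigma). $$
The contribution of $\sigma$ to $\Delta(\nu_K,\mu_K)$ is thus at least $\nu_K(\sigma)\kappa_\sigma(w_K(\sigma))$. Histories with $v_\sigma\in K$ contribute nonnegative terms, so
$$ H(\nu_K|\mu_K)\ge\sum_\sigma\nu_K(\sigma)\,\kappa_\sigma\big(w_K(\sigma)\one_{\{v_\sigma\notin K\}}\big). $$
We average over $K$ and apply Jensen's inequality given $\sigma$. The average of $w_K(\sigma)\one_{\{v_\sigma\notin K\}}$ given $\sigma$ is $w_1(\sigma)$. So the left side of (\ref{upper}) is at least the left side of (\ref{half}), which proves the claim. \qed

\section{The ghost field and the halving step}

From now on $G\in\G(d,\alpha)$, and until Section 6 we assume $p\in(0,1)$. Let $h\in(0,1)$, and color each vertex green with probability $h$, independently of everything else. A cluster is {\em green} if it is infinite or contains a green vertex. For a finite vertex set $A$, let $N(A)$ now denote the number of green clusters meeting $A$, where all infinite clusters together count as one. Put
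$$ f(A)=(N(A)-1)_+ . $$

\begin{lemma}\label{glue}
Let $L,R$ be finite vertex sets and let $u=\prob(N(L\cap R)=0)$. Then
$$ (1-u^{1/8})\,\E f(L\cup R)\le\E f(L)+\E f(R). $$
\end{lemma}

\noindent{\bf Proof.} Consider first a finite graph with roots, with $N$ and ${\cal B}$ as in Proposition \ref{three} and $Y=L\cap R$. If $N(L)=0$, or $N(R)=0$, or some rooted cluster meets both sets, then $f(L\cup R)\le f(L)+f(R)$. Otherwise ${\cal B}$ occurs and $f(L\cup R)=f(L)+f(R)+1$. Hence
$$ \E f(L\cup R)\le\E f(L)+\E f(R)+\prob({\cal B}), $$
and Proposition \ref{three} gives the inequality.

If $G$ is finite, attach a separate root to each vertex by an edge that is open with probability $h$. This identifies the two meanings of $N$. If $G$ is infinite, do this for the vertices of $B(m)$, and identify all vertices outside $B(m)$ to one further root. For each finite $A$, the number of rooted clusters meeting $A$ equals $N(A)$ for all large $m$. The inequality passes to the limit by bounded convergence. \qed

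We apply this along paths. Define
$$ b_j=2^{\lfloor j/2\rfloor},\qquad \ell_0=2,\qquad \ell_{j+1}=2\ell_j-b_j . $$
Since $\sum_{j\ge0}b_j2^{-j-1}=3/2$, we have $\ell_j\ge2^{j-1}$. Let $F_j$ be the supremum of $\E f(A)$ over the vertex sets $A$ of self-avoiding paths with at most $\ell_j$ vertices. Let $u_j$ be the supremum of $\prob(N(Y)=0)$ over finite sets $Y$ with $|Y|\ge b_j$.

Consider a path with more than $\ell_j$ and at most $\ell_{j+1}$ vertices. It is covered by its first $\ell_j$ vertices and its last $\ell_j$ vertices, and these two parts share at least $b_j$ vertices. Lemma \ref{glue} gives $F_{j+1}\le2F_j/(1-u_j^{1/8})$, and therefore
\begin{equation}\label{halving}
F_J\le2^JF_0\prod_{j<J}\big(1-u_j^{1/8}\big)^{-1}.
\end{equation}

\section{Ghost field analysis}

The next two lemmas bound $F_0$ and $u_j$, and the third bounds the volume of balls. The first is the estimate of \cite{AKN,GGR}, in the form of Hutchcroft's two-ghost inequality \cite{H1}. We include its proof so as to treat finite and infinite graphs together.

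\begin{lemma}\label{twoarm}
We have $F_0\le20\sqrt{dh}/p$.
\end{lemma}

\begin{lemma}\label{hit}
Let $Y$ be a set of $b$ vertices, let $v\ge1$, and let $X_v$ be the number of $y\in Y$ with $|\C(y)|\ge v$. Then ${\rm Var}\,X_v\le4dbv^3$, and for every $k\ge v$,
$$ \prob(N(Y)\ge1)\ge\frac{(1-e^{-hk})^2\,\pi(k)^2}{\pi(v)^2+4dv^3/b}. $$
\end{lemma}

\begin{lemma}\label{growth}
There is an absolute constant $a>0$ such that $|B(r)|\ge\min\{ar^{2+\alpha},n\}$ for all integers $r\ge1$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{twoarm}.} Let ${\cal L}_e$ be the event that the endpoints of $e$ lie in distinct green clusters, at least one of them finite. Then $F_0=\max_{e\ni o}\prob({\cal L}_e)$. Put $\xi_e=p$ if $e$ is closed and $\xi_e=p-1$ if $e$ is open. Let $M_e$ be the number of finite green clusters touching $e$. Opening a closed edge $e$ lowers $M_e$ by one on ${\cal L}_e$ and leaves it unchanged otherwise. Hence $\E[\xi_eM_e]=p\,\prob({\cal L}_e)$.

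For a finite cluster $K$ let $\xi(K)$ be the sum of $\xi_e$ over the edges touching $K$. For every finite green cluster $K$ and every edge $e$ touching it, let each endpoint of $e$ send mass $\xi_e/(2|K|)$ to each vertex of $K$. The total absolute mass leaving a vertex is at most $d$. The mass-transport principle \cite[Chapter 8]{LP} then gives
$$ \frac p2\sum_{e\ni o}\prob({\cal L}_e)=\E\Big[\frac{\xi(\C(o))}{|\C(o)|};\ \C(o)\hbox{ finite and green}\Big]. $$

Reveal the edges touching $\C(o)$ one at a time. The partial sums of the $\xi_e$ form a martingale whose increments have variance at most $1/4$. It ends at $\xi(\C(o))$ after at most $d|\C(o)|$ steps. By Doob's $L^2$ inequality,
$$ \E\big[\,|\xi(\C(o))|;\ |\C(o)|\le m\big]\le\sqrt{dm}. $$
A finite cluster $K$ is green with conditional probability at most $\min\{1,h|K|\}$. Splitting according to $2^j\le|\C(o)|<2^{j+1}$, we get
$$ \frac p2F_0\le\sum_{j\ge0}\min\{h,2^{-j}\}\sqrt{d\,2^{j+1}}\le10\sqrt{dh}. $$
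\qed

\noindent{\bf Proof of Lemma \ref{hit}.} The variable $X_v$ depends on finitely many edges. Let $\delta_e$ be the change in $X_v$ caused by opening $e$. The Efron--Stein inequality gives
$$ {\rm Var}\,X_v\le p\sum_e\E[\delta_e^2;\ e\hbox{ closed}]. $$
We have $\delta_e\le2v$. Also $\delta_e=0$ unless $e$ touches a cluster that meets $Y$ and has fewer than $v$ vertices, and there are at most $dbv$ such edges. This proves the variance bound.

Let $X$ be the number of $y\in Y$ whose cluster is green and has at least $k$ vertices. Then $X\le X_v$ and $\E X\ge(1-e^{-hk})\pi(k)b$. The second assertion follows from $\prob(X>0)\ge(\E X)^2/\E X_v^2$. \qed

\noindent{\bf Proof of Lemma \ref{growth}.} We use the following theorem of Tessera and Tointon (\cite[Corollary 1.17]{TT1}; see also the introduction of \cite{TT2}). There are absolute constants $a_0>0$ and $A_0<\infty$ such that, in any connected locally finite transitive graph, if $|B(r)|\le a_0r^3$ for some $r\ge1$, then $|B(s)|\le A_0(s/r)^2|B(r)|$ for all $s\ge r$.

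If $G$ is infinite, the second inequality cannot hold for all $s$, so $|B(r)|>a_0r^3$ for all $r$. Suppose that $G$ is finite with diameter $s$. For $r>s$ we have $|B(r)|=n$. For $r\le s$, either $|B(r)|>a_0r^3$, or
$$ |B(r)|\ge\frac{r^2n}{A_0s^2}\ge\frac{r^2s^\alpha}{A_0}\ge\frac{r^{2+\alpha}}{A_0}. $$
\qed

\section{The two-arm bound at a flat scale}

Set
$$ \eps=\alpha/20,\qquad\gamma=(\alpha/40000)^8 . $$
We make no attempt to optimize these values. Call a real number $k\ge2$ {\em flat} if
\begin{equation}\label{flat}
\pi(k)\ge(\log k)^{-\gamma}\qquad\hbox{and}\qquad\pi(v)\le\Big(\frac{2\log k}{\log v}\Big)^\gamma\pi(k)\quad\hbox{for all }v\in[2,k].
\end{equation}
In this section and the next, $k_0$ is a sufficiently large constant that depends only on $d$ and $\alpha$.

\begin{lemma}\label{far}
Let $p\in[1/d,1)$ and let $k\ge k_0$ be flat. Suppose that $x$ and $z$ are at distance at most $k^{1/2-\eps}$. Then the probability that $\C(x)$ and $\C(z)$ are distinct, both have at least $k$ vertices, and are not both infinite, is at most $k^{-\eps/2}$.
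\end{lemma}

\noindent{\bf Proof.} Take $h=\log(2/\gamma)/k$, so that $(1-e^{-hk})^2\ge1-\gamma\ge1/2$. Put $r=k^{1/2-\eps}$ and $J=\lceil\log_2(r+1)\rceil+1$. Then $\ell_J\ge r+1$, $2^J\le8r$ and $J\le\log k$.

Given the event in the lemma, both clusters are green with probability at least $1/2$. In that case $f\ge1$ on a geodesic from $x$ to $z$. So the probability in question is at most $2F_J$. By (\ref{halving}) and Lemma \ref{twoarm},
\begin{equation}\label{product}
2F_J\le Ck^{-\eps}\exp\Big(\sum_{j<J}\phi_j\Big),\qquad\phi_j=-\log\big(1-u_j^{1/8}\big),
\end{equation}
where $C$ depends only on $d$ and $\alpha$. We bound $\phi_j$ in two ranges, using the inequality $1-u^{1/8}\ge(1-u)/8$.

Suppose first that $j<\sqrt{\log k}$. Considering a single vertex of $Y$ gives $1-u_j\ge\pi(k)/2\ge1/(2\log k)$. Hence $\phi_j\le\log(16\log k)$, and these terms contribute $o(\log k)$ to the sum.

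Now suppose that $\sqrt{\log k}\le j<J$, and write $t=j/\log k\in(0,1]$. Apply Lemma \ref{hit} with $b=b_j$ and $v=b_j^{1/4}$. For $k\ge k_0$ we have $2\le v\le k$, $\log v\ge j/20$, and
$$ 4dv^3/b=4d\,b_j^{-1/4}\le\gamma(\log k)^{-2}\le\gamma\,\pi(k)^2 . $$
By (\ref{flat}) we also have $\pi(v)\le(40/t)^\gamma\pi(k)$. Therefore
$$ 1-u_j\ge\frac{1-\gamma}{(40/t)^{2\gamma}+\gamma}\ge e^{-\gamma g(t)},\qquad\hbox{where }g(t)=3+2\log(40/t). $$

Whenever $1-u\ge e^{-s}$ we have
$$ -\log(1-u^{1/8})\le19(s^{1/8}+s). $$
Indeed, for $s\le1$ this follows from $u\le\min\{s,1-1/e\}$ and $-\log(1-y)\le y/(1-y)$. For $s\ge1$ the left side is at most $s+\log8$. Since $g\ge1$, we conclude that $\phi_j\le38\gamma^{1/8}g(t)$. The function $g$ is decreasing and $\int_0^1g<13$. So the second range contributes at most
$$ 500\,\gamma^{1/8}\log k=(\eps/4)\log k . $$
Substituting in (\ref{product}) gives $2F_J\le k^{-3\eps/4+o(1)}$, uniformly in $G$ and $p$. This proves the lemma. \qed

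\section{The uniform tail bound}

We show that one flat scale forces a larger one, and that few clusters have size between the two.

\begin{lemma}\label{step}
Let $p\in[1/d,1)$ and let $k\ge k_0$ be flat.
\begin{enumerate}
\item[(i)] If $n\ge k^{1+2\eps}$, then $\prob(k\le|\C(o)|<k^{1+\eps})\le2k^{-\eps/4}$, and $k^{1+\eps}$ is flat.
\item[(ii)] If $n<k^{1+2\eps}$, then $T(k)\le k^{-\eps/4}$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Let $B$ be the ball about $o$ of radius $\lfloor k^{1/2-\eps}/2\rfloor$. Since $(1/2-\eps)(2+\alpha)\ge1+7\eps$, Lemma \ref{growth} gives $|B|\ge\min\{k^{1+2\eps},n\}$. Let $Q$ be the number of ordered pairs $(x,z)\in B^2$ for which the event of Lemma \ref{far} occurs. Then $\E Q\le k^{-\eps/2}|B|^2$.

(i) Put $k'=k^{1+\eps}$. Let $X$ be the number of $x\in B$ with $k\le|\C(x)|<k'$. At most $k'|B|$ ordered pairs of these vertices lie in a common cluster, so $X^2\le k'|B|+Q$. By transitivity and the Cauchy--Schwarz inequality,
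$$ \prob(k\le|\C(o)|<k')^2=\Big(\frac{\E X}{|B|}\Big)^2\le\frac{k'}{|B|}+k^{-\eps/2}\le2k^{-\eps/2}. $$
This gives the stated bound. Since $\pi(k)\ge1/\log k$ and $k\ge k_0$, it follows that
$$ \pi(k')\ge\pi(k)-2k^{-\eps/4}\ge(1+\eps)^{-\gamma}\pi(k). $$
Equivalently, $\pi(k')(\log k')^\gamma\ge\pi(k)(\log k)^\gamma$. This yields the first condition in (\ref{flat}) for $k'$, and the second for $v\le k$. For $v\in[k,k']$ we have $\pi(v)\le\pi(k)\le2^\gamma\pi(k')$. So $k'$ is flat.

(ii) Here $B$ is the whole graph. Let $X$ be the number of vertices $x\notin\C_1$ with $|\C(x)|\ge k$. For each such $x$, the other clusters of size at least $k$ contain $X-|\C(x)|+|\C_1|\ge X$ vertices. Hence $X^2\le Q$, and $T(k)=\E X/n\le k^{-\eps/4}$. \qed

\noindent{\bf Proof of Theorem \ref{uniform}.} We prove the second assertion. The first follows from it, because $T(k)\le\pi(k)$ and $4k^{-\alpha/100}=O((\log k)^{-\gamma})$.

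Take $C>\max\{d+1,(\log k_0)^\gamma\}$ and suppose that $\pi(k)(\log k)^\gamma\ge C$. If $p<1/d$, counting self-avoiding paths gives $\E|\C(o)|\le d+1$. Then $\pi(k)\le(d+1)/k$, which contradicts the assumption. If $p=1$ then $T=0$. So we may assume that $p\in[1/d,1)$.

Let $k_1$ maximize $\pi(v)(\log v)^\gamma$ over $v\in[2,k]$. The maximum is attained because $\pi(v)=\pi(\lceil v\rceil)$. Then $k_1$ is flat, and $k_1\ge k_0$ because $\pi\le1$. Define $k_{i+1}=k_i^{1+\eps}$. Let $I$ be the first index $i\ge1$ with $n<k_i^{1+2\eps}$, so that $I=\infty$ when $G$ is infinite.

By induction, Lemma \ref{step} applies to $k_i$ for every finite $i$ with $1\le i\le I$. Summing its bounds, for each such $i$ we get
$$ T(k_i)\le\sum_{j\ge i}2k_j^{-\eps/4}\le4k_i^{-\eps/4}. $$
Now let $m\ge k$. We may assume that $m\le n$, since otherwise $T(m)=0$. Take the largest $i\le I$ with $k_i\le m$. Then $m\le k_i^{1+2\eps}$, and so
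$$ T(m)\le T(k_i)\le4m^{-\eps/(4+8\eps)}\le4m^{-\eps/5}=4m^{-\alpha/100}. $$
\qed

\section{Criticality, finite graphs and continuity}

Whether $|\C(o)|\ge k$ can be decided by exploring the cluster until $k$ vertices have been found. This reveals at most $dk$ edges, all within distance $k$ of $o$. Coupling two values of $p$ in the usual way gives
\begin{equation}\label{lip}
|\pi_p(k)-\pi_{p'}(k)|\le dk\,|p-p'| .
\end{equation}

\noindent{\bf Proof of Theorem \ref{crit}.} Apply Theorem \ref{uniform} with $\alpha=1$. For $p<p_c$ there is no infinite cluster, so
$$ \pi_p(k)=T_p(k)\le C(\log k)^{-\gamma}. $$
Now let $p\uparrow p_c$ and use (\ref{lip}). \qed

\noindent{\bf Proof of Theorem \ref{finite}.} By increasing $C$ we may assume that $n\ge16$. We have
\begin{equation}\label{second}
\E|\C_2|\le\sqrt n+nT(\sqrt n),
\end{equation}
and Theorem \ref{uniform} bounds this by $Cn(\log n)^{-\gamma}$.

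Next put $k=n^{1/4}$, and let $X$ be the number of vertices in clusters of size at least $k$. Then $\E\big|\,|\C_1|-X\big|\le k+nT(k)$. By Lemma \ref{hit}, $\E|X-\E X|\le2\sqrt d\,n^{7/8}$. Since $\E|\C_1|=\theta_G(p)n$, we obtain
$$ \E\Big|\,|\C_1|-\theta_G(p)n\Big|\le2k+2nT(k)+2\sqrt d\,n^{7/8}\le Cn(\log n)^{-\gamma}. $$

Finally, $\pi(\sqrt n)\ge\theta_G(p)-n^{-1/2}$. If $\theta_G(p)\ge C(\log n)^{-\gamma}$ with $C$ large enough, then the second assertion of Theorem \ref{uniform} applies with $k=\sqrt n$. It gives $T(\sqrt n)\le4n^{-\alpha/200}$, and (\ref{second}) completes the proof. \qed

\noindent{\bf Proof of Corollary \ref{modulus}.} Put $k=\sqrt R$. The vertex $o$ lies in a giant cluster with fewer than $k$ vertices with probability at most $k/n\le k/R$. Hence
$$ |\theta_G(p)-\pi_p(k)|\le T_p(k)+k/R, $$
and likewise for $G'$ and $p'$. The function $p\mapsto\pi_p(k)$ is the same on both graphs, since it depends only on the ball of radius $R$. Combining this with (\ref{lip}) and Theorem \ref{uniform},
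$$ |\theta_G(p)-\theta_{G'}(p')|\le2C(\log k)^{-\gamma}+(d+2)R^{-1/2}. $$
\qed

\section{Concluding Remarks}

\begin{itemize}
\item The true decay in Theorem \ref{crit} is expected to be polynomial, and we do not prove this. Our argument compares $\pi(k)$ with $\pi(v)$ at each of about $\log k$ halving steps, where $v$ is as small as a power of $k$. It therefore tolerates only a bounded loss in $\pi$ between $k^c$ and $k$. It would be very interesting to find a version of (\ref{special}) that exploits the large clusters already present near $Y$.

\item The restriction to dimension above two comes from the exponent $1/2$ in Lemma \ref{twoarm}. We do not know whether the first bound of Theorem \ref{finite} holds for all transitive graphs of bounded degree and diameter at most $n^{1-\eps}$.

\item Proposition \ref{three} is specific to bond percolation. It fails if $x$ and $z$ are roots and a single random hyperedge joins $x$, $z$ and $Y$. The proof uses the fact that a revealed edge leads to only one new vertex, which cannot lie in both $K_1$ and $K_2$. The best possible exponent in (\ref{special}) remains to be determined.
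\end{itemize}

\end{document}
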